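\documentclass[12pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{op}{Open Problem}

\DeclareMathOperator{\bx}{box}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\setlist{itemsep=0ex,topsep=0.5ex}

\begin{document}

{\noindent\Large\bfseries\scshape Boxicity, Path Decompositions and\\[0.5ex] Graph Minors}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent\emph{Abstract.}
This paper asks how many path decompositions it takes to describe a sparse graph. The number needed to keep every two non-adjacent vertices apart is the boxicity. We prove that: (1) graphs with no $K_t$ minor have boxicity $O(t\log^{3/2}t)$, which improves the bound $O(t^2\log t)$ and is optimal up to a factor $O(\sqrt{\log t})$, and (2) $k$-degenerate graphs with maximum degree $\Delta$ have boxicity $O(k\log\Delta)$. It follows that the largest dimension of a poset with maximum degree $\Delta$ is $\Theta(\Delta\log\Delta)$, matching a lower bound of Erd\H{o}s, Kierstead and Trotter from 1991. We then ask only that the bags of the path decompositions have bounded intersections. Here the answers are exact: graphs with no $K_t$ minor need $t-1$ decompositions, and graphs of treewidth $k$ need $k+1$. This solves two open problems of Dujmovi\'c, Joret, Morin, Norin and Wood.

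\section{Introduction}
\label{Introduction}

A \emph{path decomposition} assigns an interval to each vertex of a graph, so that the ends of every edge receive intersecting intervals. Several path decompositions, one for each coordinate axis, turn each vertex into a box. Two things can be asked of these boxes. The first is that no point lies in many of them. The second is that non-adjacent vertices receive disjoint boxes. The least dimension in which the second request can be met is the \emph{boxicity} of the graph. This parameter was introduced by Roberts~\cite{Roberts69}, and is closely tied to the dimension of partially ordered sets.

The first request was studied by Dujmovi\'c, Joret, Morin, Norin and Wood~\cite{DJMNW}. They showed that for a proper minor-closed class it can be met in the product of a tree and a path, but that a product of two paths fails already for graphs of treewidth~2. They asked how much is gained from further dimensions. We answer this question, and then show that for graphs excluding a complete minor, the second request costs only a polylogarithmic factor more than the first.

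Complete multipartite graphs give a simple example. Say there are $d$ colour classes, each with at least two vertices. On the $i$-th axis, give the vertices of the $i$-th class disjoint intervals, and give all other vertices an interval that contains these. No point is in more than $d$ of the resulting boxes, and non-adjacent vertices have disjoint boxes. The boxicity is exactly $d$, because an interval graph has no induced 4-cycle, so one axis cannot serve non-adjacent pairs from two different classes. Now delete some edges. The same boxes still meet the first request, but the boxicity might be much larger. Most of this paper concerns the cost of removing such unwanted intersections.

We now give the definitions. Graphs are finite and simple unless stated otherwise. We identify a path decomposition of a graph $G$ with an assignment of closed real intervals $(I(v):v\in V(G))$ such that $I(v)\cap I(w)\neq\emptyset$ for each edge $vw$. Its \emph{bags} are the sets $\{v:x\in I(v)\}$ for $x\in\mathbb{R}$, and its \emph{width} is the largest size of a bag minus~1. The \emph{pathwidth} of $G$ is the least width of a path decomposition. Path decompositions $I_1,\dots,I_d$ assign to $v$ the box $B(v):=I_1(v)\times\dots\times I_d(v)$. They are \emph{$c$-orthogonal} if no point is in more than $c$ boxes; that is, if any $d$ bags, one from each decomposition, have at most $c$ common vertices. Pairwise intersecting boxes have a common point, so this says that the intersection graph of the boxes has no clique on $c+1$ vertices. The boxicity $\bx(G)$ is the least $d$ for which $G$ has path decompositions $I_1,\dots,I_d$ such that $B(v)\cap B(w)=\emptyset$ for all distinct non-adjacent vertices $v$ and $w$.

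We prove the following results:
\begin{itemize}
\item every $K_t$-minor-free graph has boxicity $O(t\log^{3/2}t)$ (Section~\ref{MinorClosed}),
\item every $k$-degenerate graph with maximum degree $\Delta$ has boxicity $O(k\log\Delta)$ (Section~\ref{MaximumDegree}),
\item the number of path decompositions needed for bounded intersections is exactly $t-1$ for $K_t$-minor-free graphs, and exactly $k+1$ for graphs of treewidth $k$ (Section~\ref{BoundedIntersections}).
\end{itemize}
The best previous bounds on boxicity that we know of are $O(t^2\log t)$ for $K_t$-minor-free graphs, due to Esperet and Wiechert~\cite{EW18}, and $\Delta\log^{1+o(1)}\Delta$ for graphs of maximum degree $\Delta$, due to Scott and Wood~\cite{SW20}. The third result solves Open Problems~1 and~2 of~\cite{DJMNW}.

The paper ends with consequences for posets and with lower bounds (Section~\ref{PosetConnections}). For maximum degree $\Delta$, our bound $O(\Delta\log\Delta)$ is tight, both for boxicity and for poset dimension. This closes a gap that goes back to F\"uredi and Kahn~\cite{FK86} and Erd\H{o}s, Kierstead and Trotter~\cite{EKT91}. For $K_t$-minor-free graphs we obtain the lower bound $\Omega(t\log t)$. So the exponent of $t$ is settled, but a factor $\sqrt{\log t}$ remains open.

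\section{Orderings and Codes}
\label{Orderings}

Let $[n]:=\{1,\dots,n\}$. We write $\log$ for the binary logarithm, $N(v)$ for the set of neighbours of a vertex $v$, and $N[v]:=N(v)\cup\{v\}$. An \emph{ordering} of a graph is a linear order of its vertices. A graph is \emph{$k$-degenerate} if it has an ordering in which each vertex has at most $k$ earlier neighbours. Every $n$-vertex subgraph of such a graph has at most $kn$ edges.

A \emph{non-edge} is a pair of distinct non-adjacent vertices. An ordering \emph{separates} a non-edge $uv$ if $u$ precedes every vertex in $N[v]$, or $v$ precedes every vertex in $N[u]$. The next lemma is the standard link between boxicity and orderings; see~\cite{ABC11}.

\begin{lem}
\label{OrderingLemma}
If each non-edge of a graph $G$ is separated by at least one of $b$ given orderings, then $\bx(G)\leq b$.
\end{lem}

\begin{proof}
Fix one of the orderings, and name the vertices $1,\dots,n$ accordingly. Let $I(v):=[\min N[v],v]$. If $uv$ is an edge with $u<v$, then $u\in I(u)\cap I(v)$. Hence $I$ is a path decomposition. If $u$ precedes every vertex in $N[v]$, then $I(u)$ ends before $I(v)$ begins.
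\end{proof}

Our orderings move a chosen set of vertices to the front. This separates $uv$ when $u$ is chosen and the neighbours of $v$ that precede $u$ are not. Random choices of this kind were used by F\"uredi and Kahn~\cite{FK86}, and by Adiga, Chandran and Mathew~\cite{ACM14}, who proved that $n$-vertex $k$-degenerate graphs have boxicity $O(k\log n)$. We record the choices made for each vertex as a word, in the manner of a superimposed code~\cite{KS64}. Choosing the words one at a time replaces $n$ by the number of constraints at a single vertex.

\begin{lem}
\label{CodeLemma}
Let $k,M\geq1$ be integers. Let $\prec$ be an ordering of a graph $G$, and let $F$ be a set of pairs $(u,v)$ of non-adjacent vertices with $u\prec v$. Suppose that each vertex $u$ has a family $\mathcal{A}_u$ of at most $M$ sets, each of size at most $k$, such that for every $(u,v)\in F$, some member of $\mathcal{A}_u$ contains $\{a\in N(v):a\prec u\}$. Then there are at most $2k\log(2M)$ orderings that together separate every pair in $F$.
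\end{lem}

\begin{proof}
We may assume that the members of $\mathcal{A}_u$ consist of vertices that precede $u$. Let $s:=\lfloor\log M\rfloor+1$. We choose words $w_u\in[2k]^s$ in the order $\prec$, so that for each $A\in\mathcal{A}_u$ there is a position $i\in[s]$ with
\begin{equation}
\label{Escape}
w_u(i)\notin\{w_a(i):a\in A\}.
\end{equation}
A uniformly random word fails this condition for a given set $A$ with probability at most $2^{-s}<1/M$. So a suitable $w_u$ exists.

For $i\in[s]$ and $\sigma\in[2k]$, take the ordering that lists $U_{i,\sigma}:=\{x:w_x(i)=\sigma\}$ first and the other vertices afterwards, both according to $\prec$. Consider $(u,v)\in F$. Choose $A\in\mathcal{A}_u$ containing $\{a\in N(v):a\prec u\}$, choose $i$ satisfying \eqref{Escape}, and let $\sigma:=w_u(i)$. Then $u\in U_{i,\sigma}$, and no vertex $a\in N[v]$ with $a\prec u$ is in $U_{i,\sigma}$. Thus $u$ precedes every vertex in $N[v]$ in the corresponding ordering.
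\end{proof}

\section{Minor-Closed Classes}
\label{MinorClosed}

Esperet and Joret~\cite{EJ13} showed that $K_t$-minor-free graphs have boxicity $O(t^4\log^2t)$. Esperet and Wiechert~\cite{EW18} improved this to $O(t^2\log t)$ using generalised colouring numbers. This section proves a bound that is nearly linear in the density of the minors of the graph.

\begin{thm}
\label{MinorTheorem}
Let $t\geq3$ and $d\geq1$ be integers. If $G$ is $K_t$-minor-free and every minor of $G$ is $d$-degenerate, then
\[
\bx(G)\leq 7t+4(d+1)\log\big(20(d+1)t^2\big).
\]
\end{thm}

Kostochka~\cite{Kostochka84} and Thomason~\cite{Thomason84} proved that $K_t$-minor-free graphs are $O(t\sqrt{\log t})$-degenerate. Also, $K_{d+2}$ is not $d$-degenerate. So Theorem~\ref{MinorTheorem} implies:

\begin{cor}
\label{MinorCorollary}
Every $K_t$-minor-free graph has boxicity $O(t\log^{3/2}t)$. If every graph in a minor-closed class is $d$-degenerate, where $d\geq2$, then every graph in the class has boxicity $O(d\log d)$.
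\end{cor}

The proof has two parts. First, $O(t)$ orderings separate all non-edges except for a set in which each vertex depends on only $O(t^2)$ others. Second, the remaining non-edges are separated by codes. We begin with the second part. The argument in the next lemma is familiar from work on neighbourhoods in sparse graphs; see~\cite{GHOORRVS} for example.

\begin{lem}
\label{TraceLemma}
Suppose that every minor of $G$ is $d$-degenerate. Let $W$ and $Y$ be disjoint sets of vertices. Then there is a set $Y_0\subseteq Y$ with $|Y_0|\leq d|W|$, and a family $\mathcal{A}$ of at most $\max\{1,|W|\}$ sets of size at most $d+1$, such that for each $v\in Y\setminus Y_0$, some member of $\mathcal{A}$ contains $N(v)\cap W$.
\end{lem}

\begin{proof}
If $W=\emptyset$ then take $Y_0:=\emptyset$ and $\mathcal{A}:=\{\emptyset\}$. Otherwise, let $H$ be a graph on $W$, with as many edges as possible, such that each edge $xy$ of $H$ can be assigned its own vertex in $Y\cap N(x)\cap N(y)$. Let $Y_0$ be the set of assigned vertices. Contracting each of them into one end of its edge shows that $H$ is a minor of $G$. Thus $H$ is $d$-degenerate and $|Y_0|=|E(H)|\leq d|W|$.

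Fix an ordering of $H$ in which each vertex has at most $d$ earlier neighbours. For each $x\in W$, put in $\mathcal{A}$ the set consisting of $x$ and its earlier neighbours in $H$. Every clique of $H$ is contained in a member of $\mathcal{A}$. By the maximality of $H$, the set $N(v)\cap W$ is a clique of $H$ for each $v\in Y\setminus Y_0$.
\end{proof}

Note that the conditions in the following lemma allow a vertex to be the first entry of arbitrarily many pairs.

\begin{lem}
\label{FewPairs}
Let $d,w\geq1$ be integers, and suppose that every minor of $G$ is $d$-degenerate. Let $\prec$ be an ordering of $G$, and let $F$ be a set of pairs $(u,v)$ of non-adjacent vertices with $u\prec v$, such that:
\begin{enumerate}[label=(\roman*)]
\item each vertex is the second entry of at most $w$ pairs in $F$, and
\item for each vertex $u$, the set $W_u:=\{a\prec u: a\in N(v)\text{ for some }(u,v)\in F\}$ has size at most $w$.
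\end{enumerate}
Then there are at most $4(d+1)\log(2(d+1)w)$ orderings that together separate every pair in $F$.
\end{lem}

\begin{proof}
For each vertex $u$, apply Lemma~\ref{TraceLemma} with $W=W_u$ and $Y=\{v:(u,v)\in F\}$. These sets are disjoint, since they lie on opposite sides of $u$. Call $(u,v)$ \emph{exceptional} if $v$ is in the resulting set $Y_0$. The pairs that are not exceptional satisfy the hypothesis of Lemma~\ref{CodeLemma} with $k=d+1$ and $M=w$. So at most $2(d+1)\log(2w)$ orderings separate them.

Each vertex is the first entry of at most $dw$ exceptional pairs, and the second entry of at most $w$. Let $\prec'$ be an ordering of $G$ in which each vertex has at most $d$ earlier neighbours. Rewrite each exceptional pair as $(x,y)$ with $x\prec'y$, and put the set $\{a\in N(y):a\prec'y\}$ in $\mathcal{A}_x$. Then Lemma~\ref{CodeLemma} applies to $\prec'$ with $k=d$ and $M=(d+1)w$. So at most $2d\log(2(d+1)w)$ further orderings separate the exceptional pairs.
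\end{proof}

For the first part of the proof, we partition $G$ into connected pieces by a method that goes back to Andreae~\cite{Andreae86}. It was developed by van den Heuvel et al.~\cite{HOQRS17}, and by van den Heuvel and Wood~\cite{HW18}, who took the pieces to be minimal connected subgraphs. We take them to have minimum size. The gain is property~(c) below: apart from $O(t)$ vertices, a piece contains at most three neighbours of any vertex that remains.

Let $H_1,\dots,H_n$ be a partition of $V(G)$ into \emph{parts}, each inducing a connected subgraph. Let $C_i$ be the vertex set of the component of $G-(H_1\cup\dots\cup H_{i-1})$ that contains $H_i$. Say that $H_j$ \emph{guards} $C_i$ if $j<i$ and some vertex in $H_j$ has a neighbour in $C_i$.

\begin{lem}
\label{PartitionLemma}
For $t\geq3$, every $K_t$-minor-free graph $G$ has such a partition in which, for each $i\in[n]$:
\begin{enumerate}[label=(\alph*)]
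\item $C_i=H_i\cup H_{i+1}\cup\dots\cup H_{i'}$ for some $i'\geq i$,
\item at most $t-2$ parts guard $C_i$, and
\item $H_i$ has a partition into sets $S_i,R_i^0,R_i^1,R_i^2$ (possibly empty), where $|S_i|\leq10t$, and $|N[v]\cap R_i^r|\leq1$ for all $v\in C_i$ and $r\in\{0,1,2\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $H_1,\dots,H_{i-1}$ are defined and do not cover $V(G)$. Choose a component $C_i$ of the remaining graph depth-first; that is, inside $C_j$ for the largest $j<i$ such that $C_j$ is not yet covered, and arbitrarily if there is no such $j$. This ensures~(a). For each part that guards $C_i$, choose one of its neighbours in $C_i$, and call it a \emph{terminal}. If no part guards $C_i$, then choose one terminal in $C_i$ arbitrarily. Let $H_i$ be a smallest subset of $C_i$ that contains the terminals and induces a connected subgraph.

Suppose that $H_j$ and $H_{j'}$ both guard $C_i$, where $j<j'$. Since $C_i$ is connected and adjacent to $H_{j'}$, we have $C_i\subseteq C_{j'}$. Thus $H_j$ guards $C_{j'}$, and so $H_{j'}$ contains a terminal adjacent to $H_j$. Hence $C_i$ and the parts that guard it are the branch sets of a complete minor. This proves~(b). In particular, $H_i$ has at most $t-2$ terminals.

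Let $T$ be a spanning tree of $G[H_i]$. By minimality, each leaf of $T$ is a terminal. Let $X$ consist of the terminals and the vertices of degree at least 3 in $T$. Then $|X|\leq2t$, and $T-X$ consists of fewer than $|X|$ paths. Let $S_i$ be the set of vertices at distance at most 2 from $X$ in $T$. Each of these paths has at most four vertices in $S_i$, so $|S_i|\leq5|X|\leq10t$. Root $T$ at a terminal, and let $R_i^r$ be the set of vertices in $H_i\setminus S_i$ whose depth is congruent to $r$ modulo~3.

Suppose that $v\in C_i$, and that $x$ and $y$ are distinct vertices in $N[v]\cap R_i^r$. If $\dist_T(x,y)\leq2$, then $x$ and $y$ have the same depth and a common parent. This parent is the root or has degree at least 3, so it is in $X$, contrary to $x\notin S_i$. Thus $\dist_T(x,y)\geq3$. Let $p$ and $q$ be the first two vertices after $x$ on the $xy$-path in $T$. Since $x\notin S_i$, neither $p$ nor $q$ is in $X$. So $T-\{p,q\}$ contains all the terminals and has exactly two components, one containing $x$ and one containing $y$. As $x,y\in N[v]$, the set $(H_i\setminus\{p,q\})\cup\{v\}$ induces a connected subgraph. It is a subset of $C_i$ smaller than $H_i$, which is a contradiction. This proves~(c).
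\end{proof}

By (b), the parts can be coloured in order with $t-1$ colours, so that the colour of $H_i$ differs from that of every part that guards $C_i$. Give each vertex the colour of its part. We use the following consequence repeatedly:
\begin{equation}
\label{ColourProperty}
\text{if $v\in C_i$, then no vertex of $N[v]\cap(H_1\cup\dots\cup H_{i-1})$ has the colour of $H_i$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{MinorTheorem}]
Take the partition from Lemma~\ref{PartitionLemma}, coloured as above. Call a vertex \emph{special} if it is in some $S_i$. Let $\prec_0$ be an ordering that lists $H_1,\dots,H_n$ in turn. Consider a non-edge $uv$ with $u\in H_i$ and $v\in H_j$, where $i\leq j$. If $i=j$ and at least one end is not special, then name the ends so that $u$ is not special. If $i=j$ and both ends are special, then name them so that $u\prec_0v$. There are four cases.

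\smallskip
\emph{Case 1: $v\notin C_i$.} We have $N[u]\subseteq H_1\cup\dots\cup H_{i-1}\cup C_i$. By~(a), all of these vertices precede $v$ in $\prec_0$. So the reverse of $\prec_0$ separates $uv$. One ordering deals with this case.

\smallskip
\emph{Case 2: $v\in C_i$ and $N[v]\cap H_i=\emptyset$.} For each colour, take an ordering that begins with the vertices of that colour, listed according to $\prec_0$. By \eqref{ColourProperty}, every vertex in $N[v]$ with the colour of $u$ is in a part after $H_i$. So $u$ precedes $N[v]$ in the ordering for the colour of $u$. This case uses $t-1$ orderings.

\smallskip
\emph{Case 3: $v\in C_i$ and $u$ is not special.} For each colour and each $r\in\{0,1,2\}$, take two orderings that begin with the sets $R_h^r$ of that colour, in increasing order of $h$. In the first, each $R_h^r$ is listed according to $\prec_0$, and in the second it is listed in reverse. Consider the two orderings for the set $R_i^r$ that contains $u$. By \eqref{ColourProperty}, no vertex of $N[v]$ comes before $R_i^r$. By~(c), at most one vertex of $N[v]$ is in $R_i^r$, and it is not $u$. So $u$ precedes $N[v]$ in one of the two orderings. This case uses $6(t-1)$ orderings.

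\smallskip
\emph{Case 4: $v\in C_i$, $N[v]\cap H_i\neq\emptyset$ and $u$ is special.} Let $F$ be the set of all such pairs $(u,v)$. Let $\prec$ list the special vertices first and the others afterwards, both according to $\prec_0$. Then $u\prec v$ for each $(u,v)\in F$. We check the conditions of Lemma~\ref{FewPairs} with $w:=10t^2$.

If $(u,v)\in F$ and $v\in H_j$, then $u$ is a special vertex of $H_j$ or of a part that guards $C_j$. By~(b) and~(c), there are at most $10t(t-1)$ such vertices. This gives~(i). Now fix $u\in S_i$, and let $a\in W_u$. Since $a\prec u$, we have $a\in S_h$ for some $h\leq i$. Since $a$ has a neighbour in $C_i$, either $h=i$ or $H_h$ guards $C_i$. So $|W_u|\leq10t(t-1)$, which gives~(ii). Hence at most $4(d+1)\log(20(d+1)t^2)$ orderings deal with this case.

\smallskip
The first three cases use at most $7t$ orderings. The result follows from Lemma~\ref{OrderingLemma}.
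\end{proof}

\section{Maximum Degree}
\label{MaximumDegree}

F\"uredi and Kahn~\cite{FK86} proved that posets of maximum degree $\Delta$ have dimension $O(\Delta\log^2\Delta)$. Adiga, Bhowmick and Chandran~\cite{ABC11} deduced the same bound for the boxicity of graphs, and Scott and Wood~\cite{SW20} improved both bounds to $\Delta\log^{1+o(1)}\Delta$. The next theorem strengthens these results, as well as the $O(k\log n)$ bound mentioned in Section~\ref{Orderings}.

\begin{thm}
\label{DegreeTheorem}
For all integers $k\geq1$ and $\Delta\geq2$, every $k$-degenerate graph with maximum degree at most $\Delta$ has boxicity $O(k\log\Delta)$, where the implied constant is absolute. In particular, every graph with maximum degree at most $\Delta$ has boxicity $O(\Delta\log\Delta)$.
\end{thm}

Lemma~\ref{CodeLemma} does not suffice here, since a vertex has to be separated from arbitrarily many distant vertices. Instead, all vertices draw their words from one list of polynomial size. Like F\"uredi and Kahn, we assign the words by means of the Lov\'asz Local Lemma. The difference is that we do not ask the list to work for every possible neighbourhood. It only has to work for a random one, and this saves a logarithmic factor.

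We first arrange the vertices in levels. Repeatedly removing all vertices of small degree gives levels with property~(b) below, but we also need the ends of each edge to have nearby levels.

\begin{lem}
\label{LevelLemma}
Let $G$ be a $k$-degenerate graph with maximum degree at most $\Delta$, where $k,\Delta\geq1$. Let $L:=\lfloor\log\Delta\rfloor+2$. Then there is a function $\ell:V(G)\to\{0,1,2,\dots\}$ such that:
\begin{enumerate}[label=(\alph*)]
\item $|\ell(v)-\ell(a)|\leq L$ for each edge $va$, and
\item each vertex $v$ has fewer than $8k$ neighbours $a$ with $\ell(a)\geq\ell(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $\ell\equiv0$. While some vertex $v$ has a neighbour $a$ with $\ell(a)>\ell(v)+L$, or has at least $8k$ neighbours $a$ with $\ell(a)\geq\ell(v)$, increase $\ell(v)$ by~1. It suffices to show that this process stops.

Consider any moment in the process. Let $V_j:=\{v:\ell(v)\geq j\}$ and $n_j:=|V_j|$. Levels never decrease. So for $j\geq1$, each vertex in $V_j$ has a neighbour in $V_{j+L}$, or has at least $8k$ neighbours in $V_{j-1}$. There are at most $\Delta n_{j+L}$ vertices of the first kind. The degrees in $G[V_{j-1}]$ sum to at most $2kn_{j-1}$, so there are at most $n_{j-1}/4$ vertices of the second kind. Let $M:=\max_j2^jn_j$. Since $2^L>2\Delta$, for each $j\geq1$,
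\[
2^jn_j\leq2^j\big(\Delta n_{j+L}+\tfrac14n_{j-1}\big)\leq\Delta2^{-L}M+\tfrac12M<M.
\]
Thus $M=n_0=|V(G)|$, and no level exceeds $\log|V(G)|$. Hence the process stops.
\end{proof}

We use the Local Lemma in the following form~\cite{EL75}. If each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D\geq1$ of the others, and $4pD\leq1$, then with positive probability none of them occurs.

\begin{proof}[Proof of Theorem~\ref{DegreeTheorem}]
We may assume that $k\leq\Delta$. Take $\ell$ and $L$ from Lemma~\ref{LevelLemma}. For each vertex $v$, let $r(v)\in\{0,\dots,L\}$ be the residue of $\ell(v)$ modulo $L+1$, and let
\[
A(v):=\{a\in N[v]:\ell(a)\geq\ell(v)\}.
\]
Then $|A(v)|\leq8k$. Let $q:=256\Delta^4$, and let $s$ be the least integer such that
\[
q(L+1)^2\big(\tfrac78\big)^s\leq\frac1{8\Delta^2}.
\]
Note that $s=O(\log\Delta)$.

A \emph{codebook} consists of words $w_1,\dots,w_q\in[16k]^s$ and sets $P_0,\dots,P_L\subseteq[s]$. A sequence $J$ of at most $8k$ elements of $[q]$ is \emph{good} for the codebook if its entries are distinct, and for every $j\in[q]$ and all distinct $r,r'\in\{0,\dots,L\}$, there is a position $i$ such that
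\begin{equation}
\label{Good}
i\in P_r\setminus P_{r'}\quad\text{and}\quad w_j(i)\neq w_{j'}(i)\text{ for every entry $j'\neq j$ of $J$}.
\end{equation}
A subsequence of a good sequence is good.

Choose a codebook and a sequence $J\in[q]^{8k}$ independently and uniformly at random. The probability that $J$ has a repeated entry is at most $32k^2/q\leq1/(8\Delta^2)$. Given $J$, $j$, $r$ and $r'$, the positions $i\in[s]$ satisfy \eqref{Good} independently, each with probability at least $\frac14\cdot\frac12$. By the union bound and the choice of $s$, the probability that $J$ is not good is at most $1/(4\Delta^2)$. By averaging, we can fix a codebook for which a uniformly random sequence in $[q]^{8k}$ fails to be good with probability at most $1/(4\Delta^2)$. The same bound then holds for shorter sequences.

Now choose $j(v)\in[q]$ for each vertex $v$, independently and uniformly at random. Let $E_v$ be the event that $(j(a):a\in A(v))$ is not good. It has probability at most $1/(4\Delta^2)$. Since $A(v)\subseteq N[v]$, it is mutually independent of the events $E_x$ with $\dist(v,x)>2$, and there are at most $\Delta^2$ other vertices within distance 2 of $v$. By the Local Lemma, we can fix the values $j(v)$ so that no event $E_v$ occurs.

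Fix an arbitrary ordering $\prec_0$ of $G$. For $i\in[s]$ and $\sigma\in[16k]$, let
\[
U_{i,\sigma}:=\{x\in V(G):i\in P_{r(x)}\text{ and }w_{j(x)}(i)=\sigma\}.
\]
Take two orderings that begin with $U_{i,\sigma}$, listed by decreasing level. Ties are broken by $\prec_0$ in the first, and by the reverse of $\prec_0$ in the second. This gives $32ks$ orderings in total.

Consider a non-edge $uv$ with $\ell(u)\geq\ell(v)$. At most one vertex $a\in A(v)$ has $j(a)=j(u)$. If there is such a vertex and $r(a)\neq r(u)$, then let $r':=r(a)$. Otherwise, let $r'$ be any residue other than $r(u)$. Choose $i$ satisfying \eqref{Good} for the sequence $(j(x):x\in A(v))$, with $j=j(u)$ and $r=r(u)$. Let $U:=U_{i,\sigma}$, where $\sigma:=w_{j(u)}(i)$. Then $u\in U$. Moreover, $U\cap A(v)$ is empty or equals $\{a\}$, and in the latter case $r(a)=r(u)$. In that case $\ell(a)\leq\ell(v)+L\leq\ell(u)+L$, and so $\ell(a)\leq\ell(u)$. Every vertex in $N[v]\setminus A(v)$ has a smaller level than $u$.

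So in both orderings for $U$, the vertex $u$ precedes all of $N[v]$, except possibly for one vertex $a\neq u$ with the same level as $u$. In one of the two orderings, $u$ also precedes $a$. By Lemma~\ref{OrderingLemma}, $\bx(G)\leq32ks=O(k\log\Delta)$.
\end{proof}

\section{Bounded Intersections}
\label{BoundedIntersections}

This section returns to the first request of Section~\ref{Introduction}. The least $c$ such that a graph has $d$ path decompositions that are $c$-orthogonal was also studied by Stavropoulos~\cite{Stav16}, under the name $d$-latticewidth. Illingworth et al.~\cite{IKLMMNSW} study a related notion, in which each decomposition may depend on the bags chosen from the earlier ones. Colourings give an easy upper bound, as observed in~\cite{DJMNW} for $d=2$.

\begin{lem}
\label{ColouringLemma}
If $V(G)$ can be partitioned into $d$ sets, each inducing a subgraph of pathwidth at most $p$, then $G$ has $d$ path decompositions that are $d(p+1)$-orthogonal.
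\end{lem}

\begin{proof}
Take a path decomposition of width at most $p$ of the $i$-th subgraph, and give all other vertices an interval that contains every interval used. Call the result $I_i$. A bag of $I_i$ has at most $p+1$ vertices from the $i$-th set.
\end{proof}

Graphs of treewidth less than $d$ are $d$-colourable, so $d$ path decompositions suffice for them. Dujmovi\'c et al.~\cite{DJMNW} proved that $d$ path decompositions do not suffice for treewidth $2d$, and that two do not suffice for treewidth~2. We show that the latter result extends to every dimension. As in~\cite{DJMNW}, the proof follows a small clique through the graph, and repeatedly picks a common neighbour whose box avoids certain corners.

\begin{thm}
\label{TreewidthLowerBound}
For all integers $d,c\geq1$, some graph of treewidth at most $d$ does not have $d$ path decompositions that are $c$-orthogonal.
\end{thm}

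\begin{proof}
Let $G_0$ consist of one vertex, of \emph{level} 0. Obtain $G_{n+1}$ from $G_n$ by adding, for each non-empty clique $K$ of $G_n$ with $|K|\leq d$, a set of $2^dc+1$ vertices of level $n+1$, each with neighbourhood $K$. Each $G_n$ is chordal and has no clique on $d+2$ vertices, so it has treewidth at most $d$.

Suppose that every $G_n$ has $d$ path decompositions that are $c$-orthogonal. This property depends only on the order of the endpoints on each axis, and for each $n$ there are finitely many such orders. By K\H{o}nig's Lemma, and since every countable linear order embeds in $\mathbb{Q}$, the infinite graph $G:=\bigcup_nG_n$ has $c$-orthogonal path decompositions $I_1,\dots,I_d$ by closed bounded intervals. We find a point that is in infinitely many of the boxes $B(v)$, which is a contradiction. Note that if an interval meets an interval $R$ and contains neither end of $R$, then it is contained in $R$.

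A \emph{state} is a function $h:[d]\to V(G)$, whose values we call \emph{holders}, such that:
\begin{enumerate}[label=(\roman*)]
\item the holders form a clique, and distinct holders have distinct levels, and
\item $I_i(h(i))\subseteq I_i(x)$ for each $i\in[d]$ and each holder $x$ whose level is at most that of $h(i)$.
\end{enumerate}
A \emph{transfer of $i$ to $y$} replaces the value $h(i)$ by a vertex $y$ of greater level. We require that $y$ is a holder, or is adjacent to all the holders and has greater level than all of them. We also require that $I_i(y)\subseteq I_i(x)$ for each holder $x$ of smaller level than $y$. The old value $h(i)$ is the \emph{source} of the transfer. These requirements ensure that the result is again a state. A transfer of $i$ does not enlarge the interval $I_i(h(i))$.

Every state admits a transfer. To see this, let $K$ be the set of holders, and let $n$ be their greatest level. The boxes of the holders meet in a non-empty box $R=R_1\times\dots\times R_d$. Each of the $2^dc+1$ vertices of level $n+1$ that were added for $K$ has a box that meets $R$. Each corner of $R$ is in at most $c$ boxes. So one of these vertices, say $y$, has a box containing no corner of $R$. Then for some $i$, the interval $I_i(y)$ contains neither end of $R_i$. Thus $I_i(y)\subseteq R_i$, and $i$ can be transferred to $y$.

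Start from the state that maps $[d]$ to the vertex of $G_0$. Perform transfers forever, always choosing a transfer whose source has the smallest possible level. Let $S\neq\emptyset$ be the set of coordinates that are transferred infinitely often. For $i\in S$, the intervals $I_i(h(i))$ are nested, so they have a common point $z_i$. From some time on, only coordinates in $S$ are transferred, the set $K:=\{h(j):j\notin S\}$ is fixed, and for each $i\in S$ the level of $h(i)$ exceeds the level of every vertex in $K$. We consider only these times.

At each time, let $x$ be the vertex of smallest level in $\{h(i):i\in S\}$. The level of $x$ tends to infinity, so infinitely many vertices play this role. By~(ii), $z_i\in I_i(x)$ for each $i\in S$. If $S=[d]$, then all these vertices contain $(z_1,\dots,z_d)$ in their boxes, and we are done.

Otherwise, for $j\notin S$ let $Q_j:=\bigcap_{y\in K}I_j(y)$. Since $K\cup\{x\}$ is a clique, $I_j(x)$ meets $Q_j$. Suppose that $I_j(x)\subseteq Q_j$. The holders of smaller level than $x$ are exactly the vertices in $K$, so $j$ can be transferred to $x$. The source of this transfer is in $K$. Hence the transfer that we actually choose also has its source in $K$. So it transfers a coordinate outside $S$, which is impossible. Therefore $I_j(x)$ contains an end of $Q_j$ for each $j\notin S$.

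It follows that $B(x)$ contains one of at most $2^d$ fixed points, namely those whose $i$-th coordinate is $z_i$ for $i\in S$, and whose $j$-th coordinate is an end of $Q_j$ for $j\notin S$. One of these points is in infinitely many boxes.
\end{proof}

We now determine the number of decompositions needed for two basic classes. Say that a class \emph{admits} $d$ path decompositions if there is a constant $c$ such that each graph in the class has $d$ path decompositions that are $c$-orthogonal.

\begin{thm}
\label{ExactTheorem}
For $k\geq1$, the class of graphs with treewidth at most $k$ admits $k+1$ path decompositions and no fewer. For $t\geq3$, the class of $K_t$-minor-free graphs admits $t-1$ path decompositions and no fewer.
\end{thm}

\begin{proof}
Graphs of treewidth at most $t-2$ are $K_t$-minor-free, so both lower bounds follow from Theorem~\ref{TreewidthLowerBound}. Graphs of treewidth at most $k$ are $(k+1)$-colourable, so the first upper bound follows from Lemma~\ref{ColouringLemma}.

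For the second, colour the parts from Lemma~\ref{PartitionLemma} with $t-1$ colours as before. By \eqref{ColourProperty}, distinct parts of the same colour are non-adjacent. By~(c), $G[H_i\setminus S_i]$ has maximum degree at most 2, and hence pathwidth at most~2. So each colour class induces a subgraph of pathwidth at most $10t+2$, and Lemma~\ref{ColouringLemma} applies. (Such a colouring also follows from~\cite{HW18}.)
\end{proof}

Open Problem~1 of~\cite{DJMNW} asks for the least $r$ such that, for every $c$, there is an $r$-tree all of whose supergraphs of boxicity at most $d$ contain $K_c$. It was known that $d-1\leq r\leq2d$. Open Problem~2 asks the same question for intersection graphs of convex polygons whose sides have $d$ prescribed directions. There it was known that $2\leq r\leq2d$.

\begin{cor}
\label{OpenProblems}
The answer to the first problem is $r=d$ for every $d\geq1$. The answer to the second is $r=d$ for every $d\geq2$.
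\end{cor}

\begin{proof}
Every graph of treewidth at most $d$ is a subgraph of a $d$-tree. So for boxes, the claim follows from Theorem~\ref{TreewidthLowerBound} and Lemma~\ref{ColouringLemma}.

Two disjoint convex polygons can be strictly separated by a line parallel to a side of one of them. So polygons with sides in $d$ given directions intersect if and only if their projections along each of these directions intersect. Their intersection graph therefore has boxicity at most $d$, which gives $r\leq d$. Conversely, an $r$-tree with $r<d$ is $d$-colourable. Represent the $i$-th colour class by pairwise disjoint thin parallelograms, whose long sides have the $i$-th direction and whose short sides have another of the directions. Make them long enough that any two from different classes intersect. The intersection graph contains the $r$-tree and has no clique on $d+1$ vertices.
\end{proof}

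Chandran and Sivadasan~\cite{CS07} proved that graphs of treewidth $k$ have boxicity at most $k+2$. Theorem~\ref{TreewidthLowerBound} shows that this is within one of the truth. A variant of their construction removes the remaining gap.

\begin{prop}
\label{TreewidthBoxicity}
For $k\geq1$, the maximum boxicity of a graph with treewidth at most $k$ is $k+1$.
\end{prop}

\begin{proof}
A graph of treewidth at most $k$ has no clique on $k+2$ vertices. If its boxicity is at most $k$, then it has $k$ path decompositions that are $(k+1)$-orthogonal. So the lower bound follows from Theorem~\ref{TreewidthLowerBound}.

Now let $G$ have treewidth at most $k$. It is standard that there is a rooted forest on $V(G)$ in which every edge of $G$ joins a vertex to one of its descendants, and for each vertex $u$, at most $k$ proper ancestors of $u$ have a neighbour in the subtree rooted at $u$. Colour the vertices from the roots down with $k+1$ colours, so that the colour of $u$ differs from the colours of these ancestors. This colouring is proper. Name the vertices $1,\dots,n$ in depth-first preorder, and let $\beta(v)$ be the last vertex in the subtree rooted at $v$. If $v$ has colour $i$, then let $I_i(v):=\{v\}$. Otherwise, let $I_i(v):=[\alpha,\beta(v)]$, where $\alpha$ is the first among $v$ and its neighbours of colour $i$.

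Let $uv$ be an edge, where $v$ is a descendant of $u$. Then $I_i(u)\cap I_i(v)$ contains $u$ if $u$ has colour $i$, and contains $v$ otherwise. So each $I_i$ is a path decomposition.

Let $uv$ be a non-edge with $u<v$. If $v$ is not a descendant of $u$, then $v>\beta(u)$, and $I_i(u)\cap I_i(v)=\emptyset$ for the colour $i$ of $v$. Otherwise, let $i$ be the colour of $u$. A neighbour of $v$ that precedes $u$ is a proper ancestor of $u$ with a neighbour in the subtree rooted at $u$, so it does not have colour $i$. Thus $I_i(v)$ begins after $u$, and again $I_i(u)\cap I_i(v)=\emptyset$.
\end{proof}

\section{Poset Connections}
\label{PosetConnections}

The \emph{dimension} of a poset is the least number of linear orders whose intersection is the poset. Its \emph{comparability graph} joins each two distinct comparable elements, and its \emph{maximum degree} is that of its comparability graph. We use the following two results.

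\begin{thm}[\cite{ABC11}]
\label{ABC}
If a poset is not a chain and has comparability graph $G$, then its dimension is at most $2\bx(G)$.
\end{thm}

\begin{thm}[\cite{EKT91}]
\label{EKT}
There is a constant $\delta>0$ with the following property. Form a poset on $a_1,\dots,a_n,b_1,\dots,b_n$ by including each relation $a_i<b_j$ independently with probability $1/\ln n$. Then with probability tending to $1$ as $n\to\infty$, its dimension is at least $\delta n$.
\end{thm}

Let $\Gamma_n$ be the comparability graph of this random poset. By Theorems~\ref{ABC} and~\ref{EKT}, $\bx(\Gamma_n)\geq\delta n/2$ with probability tending to~1. By Chernoff's bound, the maximum degree of $\Gamma_n$ is at most $2n/\ln n$ with probability tending to~1. This is at most $\Delta$ when $n=\lfloor\frac12\Delta\ln\Delta\rfloor$ and $\Delta$ is large. Combining these known lower bounds with Theorems~\ref{DegreeTheorem} and~\ref{ABC} gives:

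\begin{thm}
\label{PosetTheorem}
The maximum dimension of a poset with maximum degree $\Delta$ is $\Theta(\Delta\log\Delta)$. The maximum boxicity of a graph with maximum degree $\Delta$ is $\Theta(\Delta\log\Delta)$.
\end{thm}

In the same way, Corollary~\ref{MinorCorollary} shows that a poset has dimension $O(t\log^{3/2}t)$ if its comparability graph is $K_t$-minor-free.

Esperet~\cite{Esperet16} used the graphs $\Gamma_n$ to show that $m$-edge graphs can have boxicity $\Omega(\sqrt{m\log m})$. This implies that $K_t$-minor-free graphs can have boxicity $\Omega(t\sqrt{\log t})$. Estimating the complete minors of $\Gamma_n$ directly, by the usual first-moment argument~\cite{BCE80}, gives slightly more.

\begin{prop}
\label{MinorLowerBound}
For all large $t$, some $K_t$-minor-free graph has boxicity $\Omega(t\log t)$.
\end{prop}

\begin{proof}
Let $n:=\lfloor\frac1{20}t\ln t\rfloor$ and $p:=1/\ln n$. For large $t$ we have $16n/\ln n\leq t\leq n$. It suffices to show that $\Gamma_n$ is $K_t$-minor-free with probability tending to~1.

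In a model of $K_t$ in $\Gamma_n$, at least $m:=\lceil t/2\rceil$ branch sets have size at most $4n/t\leq\frac14\ln n$. Two given disjoint sets of at most this size have no edge between them with probability at least
\[
(1-p)^{(\ln n)^2/16}\geq e^{-2p(\ln n)^2/16}=n^{-1/8}.
\]
For a given family of $m$ disjoint such sets, these events are independent over the pairs of sets. So the sets are pairwise adjacent with probability at most $\exp(-\binom m2n^{-1/8})$, which is at most $\exp(-n^{3/2})$ for large $t$. There are at most $(m+1)^{2n}=\exp(O(n\log n))$ such families. The result follows from the union bound.
\end{proof}

Corollary~\ref{MinorCorollary} and Proposition~\ref{MinorLowerBound} leave a gap of $\sqrt{\log t}$. In our proof, this factor enters only through Lemma~\ref{FewPairs}, where every vertex is treated as if it had $t\sqrt{\log t}$ earlier neighbours. We were unable to remove it.

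\begin{op}
Does every $K_t$-minor-free graph have boxicity $O(t\log t)$?
\end{op}

A class of graphs admits one path decomposition exactly when it has bounded pathwidth. For a minor-closed class, this happens exactly when the class excludes a forest~\cite{RS83}. Theorem~\ref{TreewidthLowerBound} supplies one family of obstructions in each higher dimension.

\begin{op}
For $d\geq2$, which minor-closed classes admit $d$ path decompositions?
\end{op}

\begin{thebibliography}{99}
\small

\bibitem{ABC11}
A.~Adiga, D.~Bhowmick and L.~S. Chandran.
Boxicity and poset dimension.
\emph{SIAM J. Discrete Math.} 25:1687--1698, 2011.

\bibitem{ACM14}
A.~Adiga, L.~S. Chandran and R.~Mathew.
Cubicity, degeneracy, and crossing number.
\emph{European J. Combin.} 35:2--12, 2014.

\bibitem{Andreae86}
T.~Andreae.
On a pursuit game played on graphs for which a minor is excluded.
\emph{J. Combin. Theory Ser. B} 41:37--47, 1986.

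\bibitem{BCE80}
B.~Bollob\'as, P.~A. Catlin and P.~Erd\H{o}s.
Hadwiger's conjecture is true for almost every graph.
\emph{European J. Combin.} 1:195--199, 1980.

\bibitem{CS07}
L.~S. Chandran and N.~Sivadasan.
Boxicity and treewidth.
\emph{J. Combin. Theory Ser. B} 97:733--744, 2007.

\bibitem{DJMNW}
V.~Dujmovi\'c, G.~Joret, P.~Morin, S.~Norin and D.~R. Wood.
Orthogonal tree decompositions of graphs.
\emph{SIAM J. Discrete Math.} 32:839--863, 2018. arXiv:1701.05639.

\bibitem{EKT91}
P.~Erd\H{o}s, H.~A. Kierstead and W.~T. Trotter.
The dimension of random ordered sets.
\emph{Random Structures Algorithms} 2:253--275, 1991.

\bibitem{EL75}
P.~Erd\H{o}s and L.~Lov\'asz.
Problems and results on 3-chromatic hypergraphs and some related questions.
In \emph{Infinite and Finite Sets}, pp.~609--627. North-Holland, 1975.

\bibitem{Esperet16}
L.~Esperet.
Boxicity and topological invariants.
\emph{European J. Combin.} 51:495--499, 2016.

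\bibitem{EJ13}
L.~Esperet and G.~Joret.
Boxicity of graphs on surfaces.
\emph{Graphs Combin.} 29:417--427, 2013.

\bibitem{EW18}
L.~Esperet and V.~Wiechert.
Boxicity, poset dimension, and excluded minors.
\emph{Electron. J. Combin.} 25(4):\#P4.51, 2018.

\bibitem{FK86}
Z.~F\"uredi and J.~Kahn.
On the dimensions of ordered sets of bounded degree.
\emph{Order} 3:15--20, 1986.

\bibitem{GHOORRVS}
J.~Gajarsk\'y, P.~Hlin\v{e}n\'y, J.~Obdr\v{z}\'alek, S.~Ordyniak, F.~Reidl, P.~Rossmanith, F.~S\'anchez Villaamil and S.~Sikdar.
Kernelization using structural parameters on sparse graph classes.
\emph{J. Comput. System Sci.} 84:219--242, 2017.

\bibitem{HOQRS17}
J.~van den Heuvel, P.~Ossona de Mendez, D.~Quiroz, R.~Rabinovich and S.~Siebertz.
On the generalised colouring numbers of graphs that exclude a fixed minor.
\emph{European J. Combin.} 66:129--144, 2017.

\bibitem{HW18}
J.~van den Heuvel and D.~R. Wood.
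Improper colourings inspired by Hadwiger's conjecture.
\emph{J. London Math. Soc.} 98:129--148, 2018.

\bibitem{IKLMMNSW}
F.~Illingworth, N.~Karol, C.-H. Liu, P.~Micek, B.~Mohar, S.~Norin, R.~Steiner and D.~R. Wood.
Iterated treewidth. arXiv:2612.04784, 2026.

\bibitem{KS64}
W.~H. Kautz and R.~C. Singleton.
Nonrandom binary superimposed codes.
\emph{IEEE Trans. Inform. Theory} 10:363--377, 1964.

\bibitem{Kostochka84}
A.~V. Kostochka.
Lower bound of the Hadwiger number of graphs by their average degree.
\emph{Combinatorica} 4:307--316, 1984.

\bibitem{Roberts69}
F.~S. Roberts.
On the boxicity and cubicity of a graph.
In \emph{Recent Progress in Combinatorics}, pp.~301--310. Academic Press, 1969.

\bibitem{RS83}
N.~Robertson and P.~D. Seymour.
Graph minors. I. Excluding a forest.
\emph{J. Combin. Theory Ser. B} 35:39--61, 1983.

\bibitem{SW20}
A.~Scott and D.~R. Wood.
Better bounds for poset dimension and boxicity.
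\emph{Trans. Amer. Math. Soc.} 373:2157--2172, 2020.

\bibitem{Stav16}
K.~Stavropoulos.
Cops, robber and medianwidth parameters. arXiv:1603.06871, 2016.

\bibitem{Thomason84}
A.~Thomason.
An extremal function for contractions of graphs.
\emph{Math. Proc. Cambridge Philos. Soc.} 95:261--265, 1984.

\end{thebibliography}
\end{document}
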